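# Patterson's conjecture over 𝔽_q[T] for Gauss sums of prime power order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with explicit main term and power-saving error, for the sum of $n$-th order Gauss sums over the primes of degree $d$ in $\mathbb F_q[T]$. For cubic, quartic and sextic sums it holds over every field of odd characteristic on which they are defined. For every other prime power order $n\ge5$ it holds for all sufficiently large fixed $q$. The proof uses Sawin's extension of character sums by perverse sheaves and a new vanishing theorem for the homology of a Nichols algebra.

## 1. Introduction

Let $q$ be odd, let $\chi$ be a character of $\mathbb F_q^\times$ of order $n\ge3$, and let $\xi$ be the quadratic character. Put $\psi(c)=e^{2\pi i\operatorname{Tr}(c)/p}$, where $p$ is the characteristic, and $G=G(\chi)=\sum_c\chi(c)\psi(c)$. The polynomials $F,f,h,m,r,w,\pi$ below are monic, $\pi$ is irreducible, and $|F|=q^{\deg F}$. Define
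$$\Big(\frac aF\Big)=\chi\Big(\prod_{F(\alpha)=0}a(\alpha)\Big),\qquad g(r,F)=\sum_{a\bmod F}\Big(\frac aF\Big)\psi\Big(\operatorname{res}\frac{ar}F\Big),\qquad g(F)=g(1,F),$$
where roots are counted with multiplicity and $\operatorname{res}$ is the coefficient of $T^{-1}$. We study
$$S_d(\chi)=\sum_{\deg\pi=d}\frac{g(\pi)}{|\pi|^{1/2}}\qquad(d\to\infty).$$
Implied constants may depend on $q$ and $n$.

### Previous results

Patterson [P1] conjectured that the cubic analogue of this sum over $\mathbb Z[e^{2\pi i/3}]$ is asymptotic to $cX^{5/6}/\log X$. Dunn and Radziwiłł [DR] proved this under GRH, and a recent preprint [O] gives an unconditional proof. For quartic sums, David, Dunn, Hamieh and Lin [DDHL] conjecture a main term with exponent $3/4$ and prove an upper bound with exponent $5/6+\varepsilon$.

Over $\mathbb F_q[T]$ the best results I know are upper bounds.

* For $q\equiv1\pmod{2n}$, David, Florea and Lalín [DFL] prove $S_d\ll q^{(5/6+\varepsilon)d}$ when $n=3$, and $S_d\ll q^{(1-(n-2)/n^2+\varepsilon)d}$ when $n\ge4$.
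* For prime powers $n$, Ma [M] proves $|S_d|\le d^{-1}4^{d-1}q^{(1/2+1/n)(d-1)+1}$. He conjectures that the exponent $1/2+1/n$ is sharp and raises the question of a leading term.

To my knowledge, no asymptotic formula was known over any global field for order $4$, or for any prime power order $n\ge5$.

### New results

Put
$$L=32n(n+3),\qquad \kappa=\frac1{4nL^2},\qquad \theta=-\frac{G(\chi)}{G(\chi\xi)}.$$
Note that $|\theta|=1$.

**Theorem 1.** *Let $n\ge3$ be a prime power. Assume that $n\in\{3,4\}$ or that $q\ge4^{1/\kappa}$. Then*
$$S_d(\chi)=c_d\,\frac{q^{d/2+\lfloor d/n\rfloor}}d+O\big(d\,q^{(1/2+1/n-\kappa)d}\big),$$
*where $c_d$ is given by the following table.*

| | $d\equiv0 \pmod n$ | $d\equiv1 \pmod n$ | otherwise |
|---|---|---|---|
| $n$ odd | $1$ | $G$ | $0$ |
| $n$ even | $1-\theta^d$ | $G\,(1+\theta^{d-1})$ | $0$ |

Formula (1) below gives
$$S_d(\chi\xi)=-\xi(-1)^{d(d-1)/2}\theta^{-d}S_d(\chi).$$
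So the theorem also covers order $2n$ for odd prime powers $n$, and in particular sextic sums for every $q\equiv1\pmod 6$.

Since $|1-\theta^{nk}|^2+|1+\theta^{nk}|^2=4$, in all cases
$$\max\big(|S_{nk}|,|S_{nk+1}|\big)\asymp k^{-1}q^{(1/2+1/n)nk}\qquad(k\to\infty).$$
Thus the exponent conjectured by Ma is correct for these $q$. Some restriction on the degree is necessary, because scaling the roots in (1) shows that $S_d=0$ unless $n\mid d(d-1)$.

The method also improves the upper bound for many other orders.

**Theorem 2.** *Let $n\ge 3$ be odd and squarefree, or four times an odd prime. Then $S_d(\chi)\ll4^dq^{(1/2+1/n)d}$.*

For $n=15,20,105$, the exponents in [M] have $2/25$, $3/40$ and $1/35+\varepsilon$ in place of $1/n$.

The case of small $q$ with $n\ge5$ in Theorem 1 remains open, as does the asymptotic formula for the remaining orders.

### Method

We start from $\Lambda(F)=-\sum_{fh=F}\mu(h)\deg h$. Following Sawin [S], we extend the function $\mu(h)g(fh)$ from squarefree $fh$ to all pairs $(f,h)$ as the trace function of an intersection complex. The extension still detects prime powers. By Sawin's local-to-global principle, its local values and its global sums are controlled by the same Betti numbers (§2).

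The main new step is a vanishing theorem (§3). It shows that only factorizations in which $f$ or $h$ is very short can contribute to the main term. We evaluate those in §5. For $n=3,4$ the Nichols algebra has an affine Weyl group, and this makes the Betti numbers subexponential (§4). That is why no condition on the size of $q$ is needed in these cases.

## 2. The perverse extension

Let $D(F)=\prod_{i\ne j}(\alpha_i-\alpha_j)$, where the $\alpha_i$ are the roots of $F$. The Hasse–Davenport relation and Pellet's formula give (see [S, §2.2])
$$g(F)=\mu(F)(-G)^{\deg F}\chi(D(F)),\qquad \mu(F)=(-1)^{\deg F}\xi(\operatorname{disc}F).\tag1$$
Write $\mathfrak g(F)=g(F)/|F|$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. For a bidegree $(a,b)$ we always write $d=a+b$.

View $\mathbb A^a\times\mathbb A^b$ as the space of pairs $(f,h)$ of degrees $(a,b)$. Let $\mathcal K_{a,b}$ be the intersection complex, placed generically in degree $0$, that extends
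$$\mathcal L_\xi(\operatorname{disc}f)\otimes\mathcal L_\chi(D(fh))$$
from the locus where $fh$ is squarefree. Since $D(fh)=\pm D(f)D(h)\operatorname{Res}(f,h)^2$, this is one of the complexes of [S], up to a constant sign twist. Define
$$A(f,h)=q^{-d}G^a(-G)^b\operatorname{tr}\big(\mathrm{Frob}\mid(\mathcal K_{a,b})_{(f,h)}\big),\qquad \lambda(a,b)=\sum_{\deg f=a,\ \deg h=b}A(f,h).$$

Let $V$ be the super vector space with an even basis vector $x$ and an odd basis vector $y$. Give it the braiding $\zeta\cdot(\text{super flip})$, where $\zeta$ is a primitive $n$-th root of unity. Its braiding matrix is
$$q_{11}=q_{12}=q_{21}=\zeta,\qquad q_{22}=-\zeta.$$
Braided spaces of this kind are used to detect primes in [ES] and [M].

Let $B$ be the Nichols algebra of $V$, bigraded by the degrees in $x$ and $y$. Put
$$\beta_i(a,b)=\dim\operatorname{Tor}^B_i(\mathbb C,\mathbb C)_{(a,b)},\qquad \beta(d)=\sum_i\sum_{a+b=d}\beta_i(a,b).$$
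By Galois conjugation these numbers do not depend on $\zeta$. The bar complex gives $\beta(d)\le4^d$. Since $B$ is generated in degree one, only $i\ge2$ occurs when $d\ge2$.

**Proposition 3.** *The following hold for every $n\ge3$.*

1. *If $fh$ is squarefree, then $A(f,h)=\mu(h)\mathfrak g(fh)$. If $F_1=f_1h_1$ and $F_2=f_2h_2$ are coprime, then*
$$A(f_1f_2,h_1h_2)=\Big(\frac{F_1}{F_2}\Big)\Big(\frac{F_2}{F_1}\Big)A(f_1,h_1)A(f_2,h_2).$$
2. *$\sum_{fh=F}A(f,h)=0$ for $F\ne1$.*
3. *$|A(\pi^a,\pi^b)|\le\sum_i\beta_i(a,b)|\pi|^{-i/2}$.*
4. *$|\lambda(a,b)|\le\sum_i\beta_i(a,b)q^{i/2}$.*
5. *$\beta_i(a,b)=0$ unless $n\mid d(d-1)$.*
6. *$A(\pi^{nk},1)=|\pi|^{-k}$ and $A(\pi^{nk+1},1)=\mathfrak g(\pi)|\pi|^{-k}$.*

*Proof.* Part 1 follows from (1) and Sawin's twisted multiplicativity [S, Lemma 3.1].

For part 2, the multiplication map $\mathbb A^a\times\mathbb A^b\to\mathbb A^d$ is finite, so its direct image commutes with intermediate extension. It sends $\mathcal K_{a,b}$ to the intersection complex of $\mathcal L_\chi(D)\otimes\bigwedge^aP$, where $P$ is the permutation representation of $S_d$ on the roots. As $P$ has a trivial summand, $\sum_a(-1)^a[\bigwedge^aP]=0$. Now use $G^a(-G)^b=(-1)^a(-G)^d$.

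We next show that the stalk at the origin $0=(T^a,T^b)$ satisfies
$$\dim\mathcal H^{d-i}(\mathcal K_{a,b})_0=\beta_i(a,b).\tag2$$
By the contraction lemma [S, Lemma 2.16], this stalk is $H^{d-i}(\mathbb A^a\times\mathbb A^b,\mathcal K_{a,b})$.

Over $\mathbb C$, Kapranov and Schechtman [KS, Corollary 3.3.5] identify $\operatorname{Tor}_i^B(\mathbb C,\mathbb C)_{(a,b)}$ with intersection cohomology in degree $d-i$. The coefficients are the rank one local system with monodromies $-q_{11}$, $-q_{22}$ and $q_{12}q_{21}$ around $\operatorname{disc}f=0$, $\operatorname{disc}h=0$ and $\operatorname{Res}(f,h)=0$. These are the monodromies $-\zeta,\zeta,\zeta^2$ of our local system, so (2) holds in characteristic zero.

To pass to characteristic $p$, order the roots. The stalk in (2) is the $\mathrm{sgn}\boxtimes1$ isotypic part, under $S_a\times S_b$, of the stalk of the intersection complex of $\mathcal L_\chi(D)$ on the ordered space. Work over the Witt vectors of $\overline{\mathbb F}_q$, and stratify by coincidences of coordinates.

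Blowing up diagonals in the closure of a stratum makes that stratum the complement of a relative normal crossings divisor. The new boundary strata are products of the original strata with spaces $M_{0,j}$. By Abhyankar's lemma and tame base change [SGA1, XIII], direct images of lisse sheaves from strata are therefore lisse along strata and commute with base change. Deligne's truncation formula [BBD, 2.1.11] then gives a complex that is lisse along the origin and restricts to the intersection complex on both fibres. This proves (2).

The complex $\mathcal K_{a,b}$ is pure of weight $0$ [BBD], so $\mathcal H^j$ and $H^j_c$ have weights at most $j$. By [S, Lemma 3.6], the Frobenius trace at $(\pi^a,\pi^b)$ is a root of unity times the trace of $\mathrm{Frob}^{\deg\pi}$ on $(\mathcal K_{a,b})_0$. This gives part 3.

Verdier duality, the contraction lemma and (2) for $\bar\chi$ give $\dim H_c^{d+i}(\mathcal K_{a,b})=\beta_i(a,b)$. The trace formula now gives part 4.

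Scaling the roots twists the local system by $\chi^{d(d-1)}$. If this character is nontrivial, the stalk at the fixed point vanishes [S, Lemma 2.14]. This gives part 5.

Finally, Sawin and Whitehead [SW, §§1.3 and 2] evaluate the one-variable coefficients. In our normalization their formula is
$$|f|A(f,1)=\sum_{w^n\mid f}|w|^{n-1}g(f/w^n),$$
which gives part 6. ∎

**Lemma 4.** *For every $n\ge3$,*
$$d\,q^{-d/2}S_d(\chi)=-\sum_{b=0}^db\,\lambda(d-b,b)+O\Big(d\sum_{k\mid d}\beta(k)\Big).$$

*Proof.* Put $p_F(t)=\sum_{fh=F}A(f,h)t^{\deg h}$. The first term on the right is $-\sum_{\deg F=d}p_F'(1)$.

If $F$ has two distinct prime factors, then $p_F$ has a double zero at $t=1$, by Proposition 3(1) and (2). If $F=\pi$, then $-p_F'(1)=d\,\mathfrak g(\pi)$. If $F=\pi^k$ with $k\ge2$, then $|p_F'(1)|\le d\beta(k)/|\pi|$ by Proposition 3(3), and there are at most $q^{d/k}=|\pi|$ such $F$. ∎

## 3. The vanishing theorem

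In this section $n\ge3$ is a prime power. Put $d_{2k}=nk$ and $d_{2k+1}=nk+1$. By Proposition 3(5), $\operatorname{Tor}^B$ is supported in the total degrees $d_j$. In particular, $B$ has no relations of degree less than $n$.

Let $R\subset V^{\otimes n}$ be the space of relations of degree $n$. It is the lowest component of a Hopf ideal, so its elements are primitive in the braided tensor algebra.

### Two auxiliary algebras

The Radford decomposition gives $B=\bigoplus_{j<n}J_xx^j$, where $J_x$ is the bigraded subalgebra of coinvariants (see [H]). This subalgebra is stable under
$$\operatorname{ad}_x(v)=xv-\sigma(v)x,\qquad\text{where }\sigma(v)=\zeta^{\deg v}v.$$
There is a similar subalgebra $J_y$.

Suppose $n$ is even, and let $B_x=J_x[x;\sigma,\operatorname{ad}_x]$ be the Ore extension. For $v\in J_x$, the quantum binomial formula gives
$$x^nv=vx^n+\operatorname{ad}_x^n(v).$$
Reading this identity in $B$ shows that $\operatorname{ad}_x^n=0$. Hence $x^n$ is a central non-zero-divisor of $B_x$, and $B_x/(x^n)=B$. Since $4\mid n$, the scalar $-\zeta$ also has order $n$, and we construct $B_y$ in the same way.

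Write $E=\operatorname{Ext}_B(\mathbb C,\mathbb C)$. Change of rings gives the exact sequence
$$E^{i-2}_{(a-n,b)}\xrightarrow{\ z_x\ }E^i_{(a,b)}\longrightarrow\operatorname{Ext}^i_{B_x}(\mathbb C,\mathbb C)_{(a,b)}\longrightarrow E^{i-1}_{(a-n,b)}.\tag3$$
The first map is Yoneda multiplication by a class $z_x\in E^2_{(n,0)}$. There is an analogous sequence for $B_y$, with a class $z_y\in E^2_{(0,n)}$.

Let $C$ denote $B$ or, when $n$ is even, one of $B_x,B_y$. Each of these is generated by $V$, and by (3) its Tor groups are supported in the degrees $d_j$. Its relations of degree $n$ form a bigraded subspace $R_C\subset R$.

In a minimal free resolution the least degree of a generator increases strictly at each step. So $\operatorname{Tor}_i^C$ lives in degrees at least $d_i$. Let $W_i$ be its component of degree $d_i$.

**Lemma 5.** *Let $k\ge2$, and suppose that the bidegree $(a,b)$ occurs in $W_{2k+1}$. Then $\min(a,b)\le1$. Moreover, $b\le1$ if $n$ is odd or $C=B_y$, and $a\le1$ if $C=B_x$.*

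*Proof.* We first describe $W_i$ as in Berger's theory of homogeneous algebras [Be]. We have $W_0=\mathbb C$, $W_1=V$, and
$$W_i=\big(W_{i-1}\otimes V^{\otimes(d_i-d_{i-1})}\big)\cap\big(W_{i-2}\otimes R_C\big)\subset V^{\otimes d_i}.\tag4$$
Indeed, in a minimal right resolution $P_\bullet$, the space $W_i$ is the kernel of $P_{i-1}\to P_{i-2}$ in degree $d_i$. By minimality it lies in $W_{i-1}\otimes C_{d_i-d_{i-1}}$, and $d_i-d_{i-1}<n$. By induction, the differential on this space is the natural map to $W_{i-2}\otimes(V^{\otimes n}/R_C)$. This proves (4).

Now let $v\in(V\otimes R)\cap(R\otimes V)$. We compute the $(1,n)$ component of its coproduct in two ways, using that $R$ is primitive. From $v\in V\otimes R$ we get $v$. From $v\in R\otimes V$ we get $\zeta^n=1$ times the cyclic rotation of $v$, taken with super signs. So $v$ is invariant under this $(n+1)$-cycle.

By (4), every element of $W_{2k+1}$ is therefore invariant under each of the cycles
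$$(jn+1,\ jn+2,\ \dots,\ jn+n+1),\qquad0\le j<k.$$
Consecutive cycles share exactly one point, so their commutator is a 3-cycle. Conjugating by powers of the two cycles gives 3-cycles whose supports form a connected cover of $\{1,\dots,nk+1\}$. These generate the alternating group. If $n$ is odd, the $(n+1)$-cycles are odd permutations, and we get the full symmetric group.

In a word, exchanging two letters $x$ acts by $+1$, and exchanging two letters $y$ acts by $-1$. Hence an invariant of the symmetric group has $b\le1$, and an invariant of the alternating group has $\min(a,b)\le1$.

Finally, let $C=B_x$ and suppose $b\le1$. The alternating group is transitive on the words of this bidegree, so a nonzero invariant involves a word beginning with $x^n$. This contradicts (4), because $R_C$ has no component of bidegree $(n,0)$. Thus $a\le1$. The case $C=B_y$ is symmetric. ∎

The next lemma uses a filtration of the bar complex in the spirit of Ma [M], but keeps track of both degrees. Define the linear form
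$$\phi(a,b)=\frac{2d}n-\frac{b-d/L}{nL}.$$

**Lemma 6.** *Let $C=B$ if $n$ is odd, and $C=B_y$ if $n$ is even. If $\operatorname{Tor}^C_i(\mathbb C,\mathbb C)_{(a,b)}\ne0$, then $i\le\phi(a,b)+2$. For $C=B_x$ the same holds with $\phi(b,a)$.*

*Proof.* We use induction on $d$. If $d<nL$, then $i\le2d/n+1\le\phi(a,b)+2$.

Let $d\ge nL$. In each term of the reduced bar complex, distinguish the first tensor factor at which the cumulative degree is at least $nL$. The differential either preserves this factor or merges it with a neighbour. Filter by its degree. Up to a shift by one, the graded pieces are sums of complexes
$$\operatorname{Bar}_{\gamma_1}\otimes\, C_{\gamma_2}\otimes\operatorname{Bar}_{\gamma_3},\qquad\gamma_1+\gamma_2+\gamma_3=(a,b),\quad|\gamma_1|<nL\le|\gamma_1+\gamma_2|,$$
where $|\cdot|$ denotes total degree. So for some such decomposition and some $j$, both $\operatorname{Tor}_{j,\gamma_1}$ and $\operatorname{Tor}_{i-j-1,\gamma_3}$ are nonzero.

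Put $s=\gamma_1+\gamma_2$. By the induction hypothesis for $\gamma_3$, it suffices to show that $j+1\le\phi(s)$. Since $|\gamma_1|<d_{2L}$, we have $j\le2L-1$.

If $j\le2L-2$, then
$$\phi(s)\ge|s|\,\frac{2L-1}{nL}\ge2L-1\ge j+1.$$

If $j=2L-1$, then $\gamma_1$ occurs in $W_{2L-1}$. By Lemma 5 its $x$-degree is at least $n(L-1)$. So the $y$-degree $b_s$ of $s$ satisfies
$$b_s-|s|/L\le(1-1/L)(|s|-nL).$$
Therefore
$$\phi(s)\ge2L+(|s|-nL)\Big(\frac2n-\frac1{nL}\Big)\ge j+1.$$
The proof for $B_x$ is the same, with the two degrees exchanged. ∎

**Proposition 7.** *Suppose that $b\ge2d/L$ and, if $n$ is even, also that $a\ge2d/L$. Then*
$$\beta_i(a,b)=0\qquad\text{for}\quad i>\frac{2d}n-\frac d{nL^2}+3.$$

*Proof.* For odd $n$ this follows directly from Lemma 6.

For even $n$, the hypotheses say that $i$ exceeds both $\phi(a,b)+3$ and $\phi(b,a)+3$. Lowering $i$ by $2$ and one of $a,b$ by $n$ decreases $i-\phi(a,b)$ and $i-\phi(b,a)$ by at most $1/L$. We can therefore apply Lemma 6 and (3) four times in succession, and obtain
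$$E^i_{(a,b)}=z_x^2z_y^2\,E^{i-8}_{(a-2n,\,b-2n)}.$$
The class $z_x^2z_y^2$ lies in $E^8_{(2n,2n)}$, which is dual to a component of $W_8$ for the algebra $B$. But $W_8\subset W_7\otimes V^{\otimes(n-1)}$, so by Lemma 5 every bidegree of $W_8$ has a coordinate at most $n$. Hence $z_x^2z_y^2=0$. ∎

## 4. Growth of the Betti numbers

Call a word in $x,y$ *good* if its image in $B$ is not a linear combination of lexicographically larger words of the same length. The good words form a basis of $B$. Let $\mathcal U$ be the set of good Lyndon words.

Kharchenko's theorem [Kh] says that the good words are exactly the nonincreasing products of words $u\in\mathcal U$ in which each $u$ occurs fewer than $h_u$ times, for certain heights $2\le h_u\le\infty$. If $u$ has length $|u|$ and $y$-degree $b$, then a finite height $h_u$ equals the order of $(-1)^b\zeta^{|u|^2}$.

**Lemma 8.** *For every $n\ge3$, coefficientwise,*
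$$\sum_{i,a,b}\beta_i(a,b)s^it^{a+b}\le\prod_{u\in\mathcal U}\frac{1+st^{|u|}}{1-s^2t^{h_u|u|}},$$
*where the denominator is $1$ if $h_u=\infty$.*

*Proof.* Passing to an associated graded algebra cannot decrease Betti numbers. The lexicographic filtration of $B$ gives the monomial algebra whose basis is the set of good words.

Filter this algebra by the number of Lyndon factors. If $u<v$ are Lyndon words, then $uv$ is Lyndon. So the filtration is multiplicative, and its associated graded algebra is
$$\mathbb C\langle X_u:u\in\mathcal U\rangle\big/\big(X_uX_v\ (u<v),\ X_u^{h_u}\big).$$
The chains in Anick's resolution [An] of this algebra are the products, in strictly increasing order of $u$, of chains for $\mathbb C[X_u]/(X_u^{h_u})$. Their generating function is the stated product. ∎

**Proposition 9.** *If $n\in\{3,4\}$, then $\beta(d)\ll_\varepsilon(1+\varepsilon)^d$ for every $\varepsilon>0$.*

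*Proof.* It suffices to show that $\dim B_d$ grows subexponentially, since then the product in Lemma 8 converges for $s=1$ and $|t|<1$.

Write the Hilbert series of $B$ uniquely as
$$\mathscr H(X,Y)=\prod_{(a,b)\ne(0,0)}(1-X^aY^b)^{-\nu(a,b)},\qquad\nu(a,b)\in\mathbb Z.$$
Put $\nu=0$ outside $\mathbb N^2$. On the two axes we have $|\nu|\le1$.

Our braiding is of Cartan type: $q_{12}q_{21}=q_{11}^{-m_1}=q_{22}^{-m_2}$, where the least such exponents are $(m_1,m_2)=(1,4)$ for $n=3$ and $(2,2)$ for $n=4$. Put
$$s_1(a,b)=(m_1b-a,\ b),\qquad s_2(a,b)=(a,\ m_2a-b).$$

Heckenberger's reflection theorem [H] says that replacing $\mathbb C[x]/(x^n)$ by its graded dual in the decomposition $B=J_x\otimes\mathbb C[x]/(x^n)$ gives a Nichols algebra generated in degrees $s_1(1,0)$ and $s_1(0,1)$. In Cartan type the new algebra has the same values of $q_{11}$, $q_{22}$ and $q_{12}q_{21}$, and hence the same Hilbert series with respect to its own generators. So the Hilbert series of $J_x$ is $s_1$-invariant. Likewise that of $J_y$ is $s_2$-invariant. Thus $\nu(s_i\gamma)=\nu(\gamma)$ whenever both coordinates of $\gamma$ are positive.

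Let $\delta=(1,2)$ for $n=3$, and $\delta=(1,1)$ for $n=4$. If $\gamma$ is not a multiple of $\delta$, one of the reflections lowers its total degree. Repeating this, we reach an axis or leave $\mathbb N^2$. Hence $|\nu(\gamma)|\le1$ off the ray of $\delta$. It follows that
$$\mathscr H(X,Y)=\mathscr H_0(X,Y)\,\Theta(X^{\delta_1}Y^{\delta_2}),$$
where $\mathscr H_0$ is holomorphic and nonvanishing on the open unit bidisc, and $\Theta$ is a formal power series.

It remains to control $\Theta$. The space $B_d$ is the image of the quantum symmetrizer $\sum_{\tau\in S_d}\zeta^{\operatorname{length}(\tau)}\tau$, acting on $V^{\otimes d}$ with super signs. Let $e$ be the odd derivation with $e(y)=x$ and $e(x)=0$. Let $e'$ be the odd derivation with $e'(x)=y$ and $e'(y)=0$. Both commute with $S_d$, and they satisfy $e^2=0$ and $ee'+e'e=d$.

So the complex $(B_d,e)$ is exact for $d>0$, and therefore $\mathscr H(t,-t)=1$. This gives $\Theta(\pm t^{|\delta|})=\mathscr H_0(t,-t)^{-1}$. Hence $\Theta$ converges in the unit disc, and so does $\mathscr H(t,t)$. ∎

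Under the hypotheses of Theorem 1, either Proposition 9 or the bound $\beta(d)\le4^d$ gives
$$\beta(d)\ll q^{\kappa d}.\tag5$$

## 5. Factorizations with a short factor

We use two results on the series
$$\Psi(r,z)=\sum_Fg(r,F)(z/q)^{\deg F}.$$
They are due to Hoffstein, Patterson and Kazhdan–Patterson [Ho, P2, KP]; see also the account in [P3].

* **Rationality.** We have $\displaystyle\Psi(r,z)=\frac{(1-z^n)Q_r(z)}{1-qz^n}$, where $Q_r$ is a polynomial of degree at most $1+\deg r$.
* **Periodicity.** The residues at $z^n=1/q$ depend only on $r$ modulo $n$-th powers. In particular, $Q_{w^n}(z)=Q_1(z)$ at these points.

Comparing the first two coefficients gives $Q_1=1+Gz$. The trivial bound $|g(r,F)|\le|F|$, together with the degree bound, gives $Q_r(z)\ll|r|$ for $|z|\le1$.

Put $\rho=q^{-7/(8n)}$. For squarefree $m$, define
$$\Phi_m(z)=\sum_{m\mid F}\mathfrak g(F)z^{\deg F}.$$

**Lemma 10.** *The function $(1-qz^n)\Phi_m(z)$ is holomorphic and $O_\varepsilon(|m|^{n+\varepsilon})$ on $|z|\le\rho$. At the points $z^n=1/q$ it equals*
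$$(1-q^{-1})(1+Gz)\prod_{\pi\mid m}\frac1{|\pi|+1}.$$

*Proof.* Put $U_\pi=z^{n\deg\pi}$ and $\alpha_\pi=1+(1-|\pi|^{-1})U_\pi$.

Let $w$ be squarefree. If $\pi\nmid w$, then $g(w^n,\pi^j)=g(\pi^j)$. If $\pi\mid w$, then $g(w^n,\pi^j)$ equals $1$, $|\pi|^n-|\pi|^{n-1}$ and $|\pi|^ng(\pi)$ for $j=0$, $n$ and $n+1$ respectively, and it vanishes for all other $j$. Twisted multiplicativity therefore gives
$$\Psi(w^n,z)=\sum_F\mathfrak g(F)z^{\deg F}\prod_{\pi\mid w}\Big(\alpha_\pi-\big(1-U_\pi/|\pi|\big)1_{\pi\mid F}\Big).$$
By inclusion–exclusion,
$$\Phi_m(z)\prod_{\pi\mid m}\big(1-U_\pi/|\pi|\big)=\sum_{w\mid m}\mu(w)\Psi(w^n,z)\prod_{\pi\mid m/w}\alpha_\pi.$$
This gives the holomorphy and the bound.

At $z^n=1/q$ we have $U_\pi=|\pi|^{-1}$. By periodicity, each $\pi\mid m$ then contributes the factor
$$\frac{\alpha_\pi-1}{1-|\pi|^{-2}}=\frac1{|\pi|+1}.\qquad∎$$

Define $M_d=M_d(\chi)$ by
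$$\sum_dM_dz^d=\frac{1+Gz}{1-qz^n}.$$
Thus $M_{nk}=q^k$, $M_{nk+1}=Gq^k$, and $M_d=0$ otherwise.

**Proposition 11.** *Let $n$ be a prime power and assume (5). There is a power series $\mathcal R(t)=\sum_b\mathcal R_bt^b$ with*
$$\mathcal R_b\ll q^{-b/(8n)},\qquad\mathcal R(1)=0,\qquad\mathcal R'(1)=-1,$$
*such that, uniformly for $0\le b\le d$,*
$$\lambda(d-b,b)=M_d\mathcal R_b+O\big(q^{7d/(8n)+(n+3)b}\big).$$

*Proof.* Write $z_\pi=z^{\deg\pi}$ and $t_\pi=t^{\deg\pi}$. Define
$$H^0_\pi=\sum_{a+b\equiv0\ (n)}A(\pi^a,\pi^b)z_\pi^{a+b}t_\pi^b,\qquad H^1_\pi=\frac1{\mathfrak g(\pi)}\sum_{a+b\equiv1\ (n)}A(\pi^a,\pi^b)z_\pi^{a+b-1}t_\pi^b.$$
Proposition 3(2) and (6) give
$$H_\pi^0=1\ \text{ and }\ H_\pi^1=0\quad\text{at }t=1,\qquad\qquad H^0_\pi=H^1_\pi\quad\text{at }t=0.\tag6$$

*Local bounds.* For $|z|\le\rho$ and $|t|\le q^{1/(8n)}$, we claim that
$$H^0_\pi=1+O(|\pi|^{-6/5}),\qquad H^1_\pi=1-t_\pi+O(|\pi|^{-6/5}).\tag7$$
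Indeed, $|\mathfrak g(\pi)|=|\pi|^{-1/2}$, and only $i\ge2$ occurs in total degree at least $2$. By Proposition 3(3) and (5), both remainders are
$$\ll|\pi|^{-1/2+1/(8n)}\sum_{j\ge n}q^{\kappa j}|\pi|^{-3j/(4n)}\ll|\pi|^{-5/4+1/(8n)}.$$
This proves (7). By (6), (7) and the Schwarz lemma, we also have $H^1_\pi-H^0_\pi\ll|t_\pi|$ for $|t|\le1$.

*Expansion of the global series.* Put $Z(z,t)=\sum_{a,b}\lambda(a,b)z^{a+b}t^b$. By Proposition 3, $A(f,h)$ vanishes unless $fh$ is a squarefree polynomial $F$ times an $n$-th power. In that case the residue symbols in Proposition 3(1) multiply to $\mathfrak g(F)/\prod_{\pi\mid F}\mathfrak g(\pi)$. Hence, as formal series,
$$Z=\sum_F\mathfrak g(F)z^{\deg F}\prod_{\pi\mid F}H^1_\pi\prod_{\pi\nmid F}H^0_\pi=\sum_{m\ \mathrm{squarefree}}\Phi_m(z)\prod_{\pi\mid m}(H^1_\pi-H^0_\pi)\prod_{\pi\nmid m}H^0_\pi.$$

By Lemma 10 and the local bounds, the $m$-th term times $1-qz^n$ is $O(|m|^{n+1}|t|^{\deg m})$. So $(1-qz^n)Z$ is given by a uniformly convergent series of holomorphic functions on $|z|\le\rho$, $|t|\le q^{-n-3}$.

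At the points $z^n=1/q$, Lemma 10 shows that this function equals $(1+Gz)\mathcal R(t)$, where
$$\mathcal R(t)=(1-q^{-1})\prod_\pi\mathcal E_\pi(t),\qquad\mathcal E_\pi(t)=\frac{|\pi|H^0_\pi+H^1_\pi}{|\pi|+1}\bigg|_{z^n=1/q}.$$
This is well defined because $H^0_\pi$ and $H^1_\pi$ depend on $z$ only through $z^n$. Therefore
$$Z(z,t)-\frac{(1+Gz)\mathcal R(t)}{1-qz^n}$$
is holomorphic and bounded on that polydisc. Cauchy's estimate gives the asserted formula for $\lambda(d-b,b)$.

*The function $\mathcal R$.* By (7), $\mathcal E_\pi(t)=1-t_\pi/|\pi|+O(|\pi|^{-6/5})$. Since $\prod_\pi(1-t_\pi/|\pi|)=1-t$, we obtain
$$\mathcal R(t)=(1-q^{-1})(1-t)\prod_\pi\frac{\mathcal E_\pi(t)}{1-t_\pi/|\pi|}.$$
The last product converges uniformly for $|t|\le q^{1/(8n)}$. This gives the bound on $\mathcal R_b$ and shows that $\mathcal R(1)=0$.

By (6), $\mathcal E_\pi(1)=(1+|\pi|^{-1})^{-1}$. Hence
$$\mathcal R'(1)=-(1-q^{-1})\prod_\pi(1-|\pi|^{-2})^{-1}=-1.\qquad∎$$

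## 6. Proofs of the theorems

**Proof of Theorem 1.** Put $\Delta=d^2q^{(1/n-\kappa)d}$. By Lemma 4 and (5),
$$d\,q^{-d/2}S_d(\chi)=-\sum_{a+b=d}b\,\lambda(a,b)+O(\Delta).$$
We split the sum into ranges.

*The range $b<2d/L$.* By the choice of $L$, the error in Proposition 11 is $O(q^{15d/(16n)})$. Also
$$\sum_{b\ge2d/L}(d+b)|\mathcal R_b|\ll d\,q^{-d/(4nL)}.$$
So this range contributes
$$-M_d\mathcal R'(1)+O(\Delta)=M_d(\chi)+O(\Delta).$$

*The range of Proposition 7.* By Propositions 3(4) and 7 and by (5),
$$\lambda(a,b)\ll q^{\kappa d}\,q^{d/n-d/(2nL^2)}=q^{(1/n-\kappa)d}.$$
So this range contributes $O(\Delta)$. If $n$ is odd, these two ranges cover all terms, and the proof is complete.

*The range $a<2d/L$, for even $n$.* Here $-1$ is a square in $\mathbb F_q$, and $\chi\xi$ also has order $n$. Since $D(fh)=\pm\operatorname{disc}f\cdot\operatorname{disc}h\cdot\operatorname{Res}(f,h)^2$, we have
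$$\mathcal L_\xi(\operatorname{disc}f)\otimes\mathcal L_\chi(D(fh))\cong\mathcal L_\xi(\operatorname{disc}h)\otimes\mathcal L_{\chi\xi}(D(fh)).$$
Taking intermediate extensions and comparing the normalizing constants gives
$$\lambda_\chi(a,b)=\theta^d\lambda_{\chi\xi}(b,a).$$

Let $\widetilde{\mathcal R}$ be the series of Proposition 11 for $\chi\xi$. Arguing as in the first range, with $b=d-a$, we find that this range contributes
$$-\theta^dM_d(\chi\xi)\big(d\,\widetilde{\mathcal R}(1)-\widetilde{\mathcal R}'(1)\big)+O(\Delta)=-\theta^dM_d(\chi\xi)+O(\Delta).$$
Since $\theta\,G(\chi\xi)=-G$, we have $M_d(\chi)-\theta^dM_d(\chi\xi)=c_dq^{\lfloor d/n\rfloor}$. This proves the theorem. ∎

**Proof of Theorem 2.** Let $u\in\mathcal U$ have length $k$, $y$-degree $b$ and finite height $h_u$. Recall that $h_u\ge2$ is the order of $(-1)^b\zeta^{k^2}$. We claim that $h_uk\ge n$.

Every odd prime factor of $n$ divides $h_uk^2$, and hence divides $h_uk$. This proves the claim when $n$ is odd and squarefree.

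Now let $n=4l$ with $l$ an odd prime. If $k$ is odd, then $4\mid h_u$, and the claim follows. If $k$ is even, then $2l\mid h_uk$, and equality would force $k=2$ and $h_u=l$. But then $u=xy$, and $-\zeta^4$ has order $2l$, a contradiction. This proves the claim.

Only finitely many $u\in\mathcal U$ have $|u|<n/2$. Lemma 8 therefore shows that $\beta_i(a,b)=0$ unless $i\le2d/n+O(1)$. By Proposition 3(4),
$$\sum_{a+b=d}|\lambda(a,b)|\ll4^dq^{d/n}.$$
Lemma 4 completes the proof. ∎
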